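\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[OT2,OT1]{fontenc}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\sha}{\text{\usefont{OT2}{wncyr}{m}{n}SH}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sP}{\mathsf{P}}
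\newcommand{\tK}{\widetilde{K}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title[Strong $p$-converse and Kolyvagin's conjecture]{On the strong $p$-converse and Kolyvagin's conjecture at every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove Kolyvagin's conjecture on derived Heegner points for every weight two newform on $\Gamma_0(N)$ and every prime $p$, over imaginary quadratic fields of odd discriminant $\neq-3$ in which the primes dividing $Np$ split. The Selmer rank, the reduction type at $p$ and the residual representation are arbitrary, and $p=2$ is allowed. The case of rank one gives the strong $p$-converse to the theorem of Gross--Zagier and Kolyvagin for every simple quotient of $J_0(N)$ and every prime of its Hecke field.
\end{abstract}
\maketitle

\section{Statement of the main result}
Let $f=\sum a_nq^n$ be a newform of weight two on $\Gamma_0(N)$. Let $A/\Q$ be an abelian variety attached to $f$ on which the ring of integers of the Hecke field acts, and fix a parametrization $\alpha:X_0(N)\to A$ with $\alpha(\infty)=0$. Let $\lambda$ be any prime of the Hecke field, $p$ its residue characteristic, $T=T_\lambda A$ and $V=T\otimes\Q_p$. The dimension of $\Sel(\Q,V)=\rH^1_f(\Q,V)$ is the corank of the $\lambda^\infty$-Selmer group of $A$.

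Let $K$ be an imaginary quadratic field, with character $\eta_K$, such that
\begin{enumerate}
\item[(split)] every prime dividing $Np$ splits in $K$, and
\item[(disc)] the discriminant $D_K$ is odd and different from $-3$.
\end{enumerate}
Put $r^+=\dim\Sel(\Q,V)$ and $r^-=\dim\Sel(\Q,V\otimes\eta_K)$. For $m$ prime to $N$, let $K[m]$ be the ring class field and $y_m\in A(K[m])$ the Heegner point of conductor $m$. A \emph{Kolyvagin prime of level $n$} is a prime $\ell$ inert in $K$ such that $\ell+1$ and $a_\ell$ are $\lambda$-adically divisible by $p^n$. For a product $m$ of distinct Kolyvagin primes, the derived point is
$$P_m=\sum_s sD_my_m,\qquad D_m=\prod_{\ell\mid m}\ \sum_{a=1}^{\ell}a\,s_\ell^a ,$$
where $s_\ell$ generates $\Gal(K[m]/K[m/\ell])$ and $s$ runs over lifts of $\Gal(K[1]/K)$. Kolyvagin's conjecture \cite{Kol} asserts that the $\lambda$-part of $P_m$ is non-zero modulo $p^n$ for some $n$ and some $m$ composed of primes of level $n$. We prove it in the following precise form.

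\begin{thm}\label{thm:main}
Let $f$ and $\lambda$ be arbitrary, and let $K$ satisfy {\rm(split)} and {\rm(disc)}. Then $r^++r^-$ is odd, and there is an integer $C$ with the following property. For every $n$ there is a product $m$ of exactly $\max\{r^+,r^-\}-1$ distinct Kolyvagin primes of level $n$ such that
$$P_m\notin\lambda^CA(K[m])+A(K[m])_{\mathrm{tors}} .$$
\end{thm}

If $r^++r^-=1$, the theorem says that $P_1$ has infinite order. This leads to the strong $p$-converse.

\begin{cor}\label{cor:converse}
Let $f$ and $\lambda$ be arbitrary and $r\in\{0,1\}$. Then
$$\dim\Sel(\Q,V)=r\ \Longleftrightarrow\ \ord_{s=1}L(f,s)=r .$$
When these hold, $\mathrm{rk}_\Z A(\Q)=r\dim A$ and $\sha(A/\Q)$ is finite.
\end{cor}

\begin{rem}
\begin{enumerate}
\item For elliptic curves and $r=1$, Kim \cite[Theorem 1.1]{Kim} derived the implication $\Rightarrow$ from Perrin-Riou's conjecture, the Iwasawa main conjecture and the bijectivity of the restriction map at $p$. Corollary \ref{cor:converse} needs none of these hypotheses, and Theorem \ref{thm:main} also drops the hypothesis on the corank.
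\item If $p\mid N$, then (split) is just the Heegner hypothesis. We do not prove Kolyvagin's conjecture for fields in which a good prime $p$ is non-split. This restriction does not affect Corollary \ref{cor:converse}.
\end{enumerate}
\end{rem}

The first general $p$-converse theorems in rank one are due to Skinner \cite{Ski} and W.~Zhang \cite{Zha}. The strongest one so far is announced by OpenAI \cite{OA} and explained for odd $p$ by Burungale--Tian \cite{BT}. It covers elliptic curves over $\Q$ of Selmer corank at most one at every prime, which is the case $\dim A=1$ of Corollary \ref{cor:converse}.

In arbitrary rank, Kolyvagin's conjecture is known at odd good ordinary primes under hypotheses on the residual representation, by W.~Zhang \cite{Zha} and Burungale--Castella--Grossi--Skinner \cite{BCGS}. See also Sweeting \cite{Swe}. Kim \cite{Kim26} treats semi-stable elliptic curves at supersingular primes $p\geq5$, and Lei--Zhao \cite{LZ} treat good non-ordinary primes assuming one inclusion in a signed main conjecture. See \cite{Sun} for results at $p=2$. Some of these works allow fields $K$ that we exclude. To our knowledge, Theorem \ref{thm:main} is new even for elliptic curves, for instance at general primes of additive reduction.

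Our proof owes much to \cite{OA}, as presented in \cite{BT}. Tame deformations and their first order obstruction come from there. So does the plan of \S\ref{sec:theta}: a theta lift to $\mathrm{U}(3,1)$ over a real quadratic field, whose constant term factors into toric periods and is compared with a Fourier--Jacobi coefficient of index one. We assume no result of \cite{OA} or \cite{BT}. Ultrafilters were used for Heegner points in \cite{Swe}.

The argument of \cite{OA} compares two lengths at the trivial character, and this uses the low rank of four quadratic twists. We instead move away from the trivial character along the zero locus of a Kolyvagin class. This locus has codimension at most one, whereas two Selmer groups can be made to keep their dimensions only in codimension two. Hence we can shrink Selmer groups of any size while the class remains zero, and only a pointwise automorphic statement is needed. We prove that statement with theta series of a fixed weight, which allows $p=2$.

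\section{Preliminaries}
\subsection{Auxiliary fields}
Fix $K\subset\CC$ and an isomorphism $\CC\simeq\CC_p$ inducing $\lambda$, and let $\p$ be the induced prime of $K$. We extend scalars in $T$ and $V$ to a finite extension $L/\Q_p$, enlarged when necessary, with integers $\cO$ and maximal ideal $\mathfrak m$. Write $\tau$ for complex conjugation, $\varepsilon$ for the cyclotomic character and $\langle\ ,\ \rangle:V\times V\to L(1)$ for the alternating pairing. Reciprocity maps send uniformizers to geometric Frobenius elements; otherwise Frobenius means arithmetic Frobenius.

Fix a prime $q_0\mid D_K$. Choose distinct primes $d_1,d_2\equiv7\pmod 8$ such that $q_0$ is inert in $K_j=\Q(\sqrt{-d_j})$ and all other primes dividing $2NpD_K$ split in $K_j$. By quadratic reciprocity, $d_j$ splits in $K$. Let $\eta_j$ be the character of $K_j$, and put $\eta_0=1$. The field $M_j=KK_j$ is unramified at all finite places over its real subfield $F_j$.

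Let $S_j$ be a finite set of primes split in $K_j$ which properly contains the set of primes dividing $2Np$, and such that the primes above $S_j$ generate the class group of $M_j$. Let $S$ consist of $S_1$, $S_2$ and the primes dividing $D_Kd_1d_2$. Put $\tK=K[1]K_1K_2(A[p],\mu_p)$.

\begin{lem}\label{lem:image}
\begin{enumerate}
\item $V$ is absolutely irreducible over $M_1M_2$.
\item Some element of $G_{\tK}$ acts on $V$ by a scalar of infinite order and fixes every ring class field of $K$.
\item For some $g_0\in G_{\tK}$, the element $\tau g_0\tau g_0^{-1}$ has no eigenvalue $1$ on $V$.
\end{enumerate}
\end{lem}
\begin{proof}
The identity component of the Zariski closure of the image is $\GL_2$, or, if $f$ has CM, a Cartan subgroup on which $\tau$ acts non-trivially \cite{Rib}. In the second case the CM field is ramified at a prime dividing $N$, so it is not contained in $M_1M_2$. This gives (1) and (3). By \cite{Bog}, some $g\in G_{\tK}$ acts by a scalar of infinite order, and $g\tau g\tau$ satisfies (2).
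\end{proof}

\subsection{Limits of Galois groups}
Fix a non-principal ultrafilter on the positive integers. Limits over $i$ are taken along it, and ``for most $i$'' means for a set of $i$ belonging to it. A \emph{moving prime} is a sequence $r=(r_i)$ of primes tending to infinity. Distinct moving primes are distinct for most $i$. We identify a finite set of primes with its product.

Let $Q$ be a finite set of moving primes. Let $\tK_i$ be the maximal pro-$p$ extension of $\tK$ unramified outside $S\cup Q_i$, and $G_i=\Gal(\tK_i/\Q)$. By class field theory, $\Gal(\tK_i/\tK)$ has a bounded number of generators. The quotient $G_{i,n}$ of $G_i$ by the $n$-th term of the Frattini series of this subgroup therefore has order bounded in terms of $n$. The inverse limit over $n$ of the ultraproducts of the $G_{i,n}$ is a topologically finitely generated profinite group $\Delta=\Delta(Q)$. Its elements are represented by sequences in $G_\Q$. A subfield $E\subset\tK$ defines an open subgroup $\Delta_E$.

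We write $n_i$ for a sequence tending to infinity, which may be replaced by a slower one. A continuous function on $\Delta$ with values in a finitely generated $\cO$-module is a limit of functions on $G_i$ defined modulo $p^{n_i}$. Any finite list of identities between such functions holds modulo $p^{n_i}$ for most $i$. Conversely, representations of $G_i$ of bounded rank modulo $p^{n_i}$, and their $1$-cocycles, have limits on $\Delta$. Local cohomology at a moving prime is defined by the same limit. For fixed $n$, the cohomology groups modulo $p^n$ that occur below have bounded order. Hence local duality and Poitou--Tate duality pass to the limit.

\subsection{Tame characters}\label{subsec:tame}
A character $\chi:\Delta(Q)_K\to1+p\mathfrak m$ is \emph{tame} if
\begin{itemize}
\item each $r\in Q$ splits completely in $\tK$, and $\chi$ is ramified at $r$;
\item $\chi$ is a limit of characters $\chi_i:\Gal(K[Q_i]/K)\to(\cO/p^{n_i})^\times$ which are trivial on the decomposition groups above $S$.
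\end{itemize}
The trivial character $\one$ is tame, with $Q=\emptyset$. Any other tame character $\chi$ has infinite order. By Lemma \ref{lem:image}(1) and a comparison of determinants, the six representations $V\otimes\eta_j\chi^{\pm1}$ of $\Delta_K$ are then pairwise non-isomorphic.

We now deform a tame character $\chi$. Let $Q'\supset Q$ be a finite set of moving primes and $\Delta=\Delta(Q')$. Since $K[1]\subset\tK$, we can multiply $g_0$ by inertia elements above $Q$ to obtain $g\in\Delta_{\tK}$ with $\chi(g)=1$. Then $\sigma=\tau g\tau g^{-1}$ satisfies
\begin{equation}\label{eq:sigma}
\tau\sigma\tau=\sigma^{-1},\qquad\chi(\sigma)=\varepsilon(\sigma)=1,\qquad\det(1-\sigma\mid V)\neq0 .
\end{equation}
Let $\Delta^0\subset\Delta_{\tK}$ be the common kernel of $V$ and $\chi$, and let $z$ be a commutator of two elements of $\Delta^0$. Represent $\sigma$ by elements $\sigma_i\in G_{\tK}$ fixing $\mu_{p^{n_i}}$, and $z$ by commutators $z_i$ of such elements.

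Take a finite set of primes $S'_i\supset S\cup Q'_i$. Take a finite Galois extension $E_i/\Q$ whose group surjects onto $G_{i,i}$ and which contains all $p^{n_i}$-th roots of the $S_i'$-units of $K$. Both may be enlarged at will. Choose primes $\mathfrak R,\mathfrak R'$ of $E_i$, above distinct large primes $r_i,r_i'$, with Frobenius elements $\sigma_i$ and $\sigma_iz_i$. Fix a generator of $\Z_p(1)$, so that power residue symbols take values in $\Z/p^{n_i}$. With $h_K$ the class number, put
\begin{equation}\label{eq:psi}
\psi_{\mathfrak R}(\mathfrak a)=\Bigl(\frac{x/\bar x}{\mathfrak R}\Bigr)=\Bigl(\frac{x}{\mathfrak R}\Bigr)+\Bigl(\frac{x}{\tau\mathfrak R}\Bigr),\qquad\mathfrak a^{h_K}=(x).
\end{equation}
This is a ring class character of conductor $r_i$. As $z_i$ acts trivially on the Kummer extension in $E_i$, the difference $\psi_{\mathfrak R'}-\psi_{\mathfrak R}$ vanishes on the decomposition groups above $S_i'$. Its limit $\psi_z$ is $\Z_p$-valued and is ramified at $r$ and $r'$.

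Do this for two commutators $z_1,z_2$, using four distinct moving primes. We call
$$\chi_t=\chi\cdot(1+pt_1)^{\psi_{z_1}}(1+pt_2)^{\psi_{z_2}}$$
a \emph{deformation} of $\chi$. It is a character with values in $\Lambda=\cO[[t_1,t_2]]$. Its specialization at a point of the open unit polydisc is tame, once we omit the primes of $\psi_{z_k}$ when $t_k=0$.

\subsection{Selmer groups}\label{subsec:selmer}
A moving prime is a \emph{Kolyvagin prime} if it is inert in $K$ and its Frobenius acts on $V$ as $\tau$. Fix a finite set $m$ of them. For a tame character $\chi$ and $U=V\otimes\eta_j\chi$, put $\rH^1(U)=\rH^1(\Delta(Q\cup m)_K,U)$. The formula $\bar c(g)=\tau c(\tau g\tau)$ identifies this space with the cohomology of the Cartier dual $V\otimes\eta_j\chi^{-1}$. Local conditions are called self-dual with respect to this identification.

The local cohomology of $U$ vanishes above $Q$ and above $S\setminus\{p\}$. At $\p$, $\bar\p$ and $\ell\mid m$ the local representation does not depend on $\chi$. The space $\rH^1(K_\p,U)$ is a plane. The space $\rH^1(K_\ell,U)$ is the sum of two self-dual planes: the unramified classes, and the transverse classes, which are those split by $K[\ell]$. We use the following subspaces of $\rH^1(U)$.
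\begin{itemize}
\item $\Sel^j_\q(\chi)$, for $j\in\{0,1,2\}$ and $\q\in\{\p,\bar\p\}$: the classes trivial at $\q$ and unramified at $m$.
\item $\Sel_{m'}(\chi)$, for $m'\mid m$ and $j=0$: the classes which lie in $\rH^1_f$ above $p$, are transverse at $m'$ and are unramified at $m/m'$.
\item The \emph{strict groups}: $\Sel^0_\p(\chi)\cap\Sel^0_{\bar\p}(\chi)$ and, for $\ell m'\mid m$, the kernel of localization at $\ell$ on $\Sel_{m'}(\chi)$.
\end{itemize}
The conditions of the first two kinds are self-dual. If $X$ is a strict group, let $X^{\mathrm{rel}}$ be obtained by removing the condition above $p$, respectively at $\ell$. By Poitou--Tate duality, its image in the four-dimensional local space is its own annihilator. Thus
\begin{equation}\label{eq:relax}
\dim X^{\mathrm{rel}}=\dim X+2 .
\end{equation}
Deformations are always taken with $Q'=Q\cup m$.

\begin{lem}\label{lem:represent}
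Let $\chi_t$ be a deformation and $X$ one of the groups above. There is a finitely generated $\Lambda[1/p]$-module $Y_X$ such that $X(\chi_t)$ is dual to the fibre of $Y_X$ at $t$, for $t$ near $0$. For a quotient $R$ of $\Lambda[1/p]$, the classes with coefficients in $R$ satisfying the conditions of $X$ form the module $\mathrm{Hom}(Y_X,R)$.
\end{lem}
\begin{proof}
Each class contains a unique cocycle vanishing on the element of Lemma \ref{lem:image}(2). A cocycle is determined by its values on finitely many generators, subject to $\Lambda$-linear relations. The local conditions are further linear relations, because the local representations at $p$ and $m$ are constant. If $t_k=0$ and $t$ is small, every class is unramified at the primes of $\psi_{z_k}$ by \eqref{eq:sigma}, so omitting these primes changes nothing.
\end{proof}

\subsection{Parity}
Let $K_\infty$ be the anticyclotomic $\Z_p$-extension of $K$.

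\begin{lem}\label{lem:parity}
Let $\chi_t$ be a deformation of a tame character, or the universal character of $\Gal(K_\infty/K)$, and $U_t=V\otimes\eta_j\chi_t$. Call $t$ good if $U_t$ has no local invariants above $S$ or at the moving primes of the family. Then $\dim\Sel^j_\q(\chi_t)$ has the same parity at all good points. If $\chi_t$ has finite order, this parity is opposite to that of $\dim\rH^1_f(K,U_t)$.
\end{lem}
\begin{proof}
We may take $m=\emptyset$. Fix a good point $x$. By Lemma \ref{lem:image}(2), restriction of $\rH^1(U_x)$ to the kernel of the whole family in $\Delta_{\tK}$ is injective. Choose finitely many elements of this kernel on which no non-zero class vanishes identically. Allow ramification at new moving primes having these Frobenius elements. They split in $K$, and the family is locally trivial there.

Let $\mathcal H_t$ be the sum of the local $\rH^1$ above $p$ and above the new primes. On a Zariski neighbourhood of $x$ these spaces form a vector bundle, with the non-degenerate symmetric form $\sum_v\mathrm{inv}_v(c\cup\bar c')$. The enlarged global $\rH^1$ injects into $\mathcal H_t$ at $x$, hence near $x$, by semicontinuity as in Lemma \ref{lem:represent}. Its image is Lagrangian by Poitou--Tate duality. It therefore has constant dimension and is a Lagrangian subbundle.

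The group $\Sel^j_\q(\chi_t)$ is the intersection of this subbundle with the Lagrangian subbundle of local conditions. The parity of the dimension of such an intersection is locally constant, and the parameter space is irreducible. Finally, the Lagrangians defining $\Sel^j_\q$ and $\rH^1_f$ meet in codimension one, so they lie in opposite families.
\end{proof}

The next result is due to Nekov\'a\v{r} for odd $p$ \cite{Nek13}. We follow his strategy in order to include $p=2$.

\begin{prop}\label{prop:parity}
For every $f$ and $\lambda$, we have $\dim\Sel(\Q,V)\equiv\ord_{s=1}L(f,s)\pmod2$. Consequently $r^++r^-$ is odd, and every $\Sel^j_\q(\one)$ has even dimension.
\end{prop}
\begin{proof}
For the first assertion we are free to choose $K$. By \cite[Theorem B]{FH}, there are quadratic twists of analytic rank at most one with prescribed behaviour at finitely many places. So we may assume that $f\otimes\eta_K$ has analytic rank at most one, and then this rank equals $r^-$ \cite{GZ,KL}. If $f$ has CM, we also require $K$ to be ramified at an odd prime which is inert in the CM field. The prime of $K$ above it splits completely in $K_\infty$, so $K_\infty$ does not contain the CM field.

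By \cite[Theorem 4.1]{CV}, the image in $A$ of some CM point of $p$-power conductor has a non-zero $\chi$-component for a finite order character $\chi$ of $\Gal(K_\infty/K)$. As $A$ does not acquire CM over $K_\infty$, this implies $\dim\rH^1_f(K,V\otimes\chi^{\pm1})=1$ \cite[Theorem 3.2]{Nek07}. Characters of finite order are good points. By Lemma \ref{lem:parity}, $r^++r^-$ is odd. The sign of $f$ over $K$ is $-1$, so the first assertion follows.

Return to the given $K$. Each $f\otimes\eta_j$ satisfies the Heegner hypothesis, so it has sign $-1$ over $K$. The first assertion shows that $\dim\rH^1_f(K,V\otimes\eta_j)$ is odd, and Lemma \ref{lem:parity} gives the rest.
\end{proof}

\subsection{Kolyvagin classes}
Let $\chi$ be tame and $m'\mid m$. The Kummer class of $D_{m'_i}y_{Q_im'_i}$ in $\rH^1(K[Q_im'_i],T/p^{n_i})$ is invariant under $\Gal(K[Q_im_i']/K[Q_i])$. By Lemma \ref{lem:image}(2), a fixed power $p^e$ kills the invariants of $T/p^{n}$ over all ring class fields. Hence $p^{2e}$ times this class descends canonically to $K[Q_i]$. Corestrict it to $\rH^1(K,(T/p^{n_i})\otimes\chi_i)$, and let $\kappa_{m'}(\chi)\in\rH^1(V\otimes\chi)$ be the limit. Let $\log:A(\CC_p)\to\CC_p$ be the logarithm attached to the differential of $f$.

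\begin{prop}\label{prop:kolyvagin}
\begin{enumerate}
\item $\kappa_{m'}(\chi)\in\Sel_{m'}(\chi)$.
\item If $\ell m'\mid m$ and $\kappa_{\ell m'}(\chi)=0$, then $\kappa_{m'}(\chi)$ is trivial at $\ell$.
\item For every deformation $\chi_t$ there is a class over $\Lambda[1/p]$, satisfying the conditions of $\Sel_m$, whose value at each small $t$ is a non-zero multiple of $\kappa_m(\chi_t)$.
\item If $\kappa_1(\chi)=0$, then $\sum_{s\in\Gal(K[Q_i]/K)}\chi_i(s)^{\pm1}\log\alpha(sx_i)\to0$ for both signs and for any Heegner points $x_i\in X_0(N)$ of conductor $Q_i$.
\end{enumerate}
\end{prop}
\begin{proof}
The local properties of derived classes are in \cite[\S6]{Gro} and \cite[\S1.7]{How}, and for arbitrary $\lambda$ in \cite[\S5]{Nek07}. Above $p$, the descended class becomes a Kummer class over an unramified extension. So it is one after multiplication by the order of the component group. At $\ell\mid m'$ it is transverse up to a factor $2$, since $D_\ell$ acts on reductions by $\ell(\ell+1)/2$. At each place above $\ell$, the singular part of the class for $\ell m'$ is the image of the class for $m'$ under a fixed isomorphism from the unramified part to the singular quotient. This gives (1) and (2).

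The same construction applies to $\chi_t$ over $\Lambda$. By the norm relation, omitting a prime $r=w\bar w$ at which $\chi_t$ is unramified changes the class by the factor $a_r-\chi_t(w)-\chi_t(\bar w)$. At $t=0$ this is $\tr(\sigma\mid V)-2\neq0$, which gives (3).

Finally, $\chi_i$ is trivial at $p$, and $\log$ is bounded on $A(\Q_p)$. The vanishing of $\kappa_1(\chi)$ at $\p$ and at $\bar\p$ thus gives (4) with one sign for $y_{Q_i}$, and with the other sign for $\tau y_{Q_i}$. The images in $A$ of any two Heegner points of the same conductor agree up to Galois conjugation over $K$, sign and torsion. So (4) holds in general.
\end{proof}

\subsection{The automorphic input}
The following theorem is proved in \S\ref{sec:theta}.

\begin{thm}\label{thm:theta}
There is a set $\mathcal R$ of tame characters with the following properties.
\begin{enumerate}
\item $\one\in\mathcal R$.
\item If $\chi\in\mathcal R$ and $\chi_t$ is a deformation of $\chi$, then $\chi_t\in\mathcal R$ for all small $t$.
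\item If $\chi\in\mathcal R$ and $\kappa_1(\chi)=0$, then $\Sel^0_\q(\chi)\oplus\Sel^j_\q(\chi)\neq0$ for $j=1,2$ and $\q=\p,\bar\p$.
\end{enumerate}
\end{thm}

\section{Proof of Theorem \ref{thm:main}}
We begin with the usual rank lowering argument, as in \cite[\S1.5]{How}.

\begin{lem}\label{lem:lower}
There is a set $m$ of $\max\{r^+,r^-\}-1$ moving Kolyvagin primes such that $\dim\Sel_m(\one)=1$.
\end{lem}
\begin{proof}
The eigenspaces of $\tau$ on $\Sel_1(\one)$ have dimensions $r^\pm$. Suppose that some primes $m$ have been chosen, and let $\ell$ have Frobenius $\tau a$ with $a\in\Delta^0$. The localization at $\ell$ of a class $c\in\Sel_m(\one)^\pm$ is $(1\pm\tau)c(a)$. If $c\neq0$, then $c(\Delta^0)$ spans $V$ by Lemma \ref{lem:image}. A group is not the union of two proper subgroups, so we can choose $a$ for which localization is non-zero on each non-zero eigenspace.

Each eigenspace of $\rH^1(K_\ell,V)$ is a hyperbolic plane, whose isotropic lines are its unramified and transverse parts. By Poitou--Tate duality, the Selmer group relaxed at $\ell$ maps onto one of these two lines. Passing from $m$ to $\ell m$ therefore lowers each non-zero dimension by one, and replaces a zero dimension by one. The sum of the two dimensions stays odd. So their maximum drops by one at each step, until they are $1$ and $0$.
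\end{proof}

Fix such an $m$. The next proposition obstructs two Selmer groups in independent directions.

\begin{prop}\label{prop:obstruct}
Let $\chi\neq\one$ be tame. For $k=1,2$, let $X_k\subset\rH^1(U_k)$ be one of the groups of \S\ref{subsec:selmer}, and let $c_k\in X_k$. Let $c_k'\in\rH^1(U_k)$ be such that $\bar c_k'$ satisfies the local conditions dual to those of $X_k$. Assume that $c_1\wedge c_1'$ and $c_2\wedge c_2'$ are linearly independent in $\bigwedge^2\bigl(\bigoplus_j\rH^1(V\otimes\eta_j\chi)\bigr)$. Then $\chi$ has a deformation with no non-zero tangent vector along which both $c_1$ and $c_2$ lift with their local conditions.
\end{prop}
\begin{proof}
For a pair $(c,c')=(c_k,c_k')$ and $a,b\in\Delta^0$, put
$$o_k(a,b)=\langle c(a),\bar c'(b)\rangle-\langle c'(a),\bar c(b)\rangle-\langle c(b),\bar c'(a)\rangle+\langle c'(b),\bar c(a)\rangle .$$
The six representations $U=V\otimes\eta_j\chi^{\pm1}$ are absolutely irreducible and distinct, and restriction to $\Delta^0$ is injective on their $\rH^1$ by Lemma \ref{lem:image}(2). Hence the image of $\Delta^0$ spans $\bigoplus_U\mathrm{Hom}(\rH^1(U),U)$, and $o_k$ extends bilinearly to this space. Let $\ell_1,\ell_2$ be linear forms on $\bigoplus_j\rH^1(V\otimes\eta_j\chi)$, and let $\langle v,v'\rangle=1$. Take $a,b$ in the span such that $c(a)=\ell_1(c)v$, $\bar c(a)=0$, $c(b)=0$ and $\bar c(b)=\ell_2(c)v'$ for all classes $c$. Then $o_k(a,b)=(\ell_1\wedge\ell_2)(c_k\wedge c_k')$. So $o_1$ and $o_2$ are linearly independent on $\Delta^0\times\Delta^0$. Choose $z_l=[a_l,b_l]$, for $l=1,2$, with $\det(o_k(a_l,b_l))\neq0$.

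Represent $c$ and $c'$ by cocycles vanishing at $\sigma$, and scale them to be integral. By \eqref{eq:sigma}, $d=\bar c'$ also vanishes at $\sigma$. All local invariants of $c\cup d$ are zero. By the Hasse principle for the Brauer group, for most $i$ we have $c\cup d=\partial\beta$ with a cochain $\beta:G_K\to\cO/p^{n_i}(1)$. Construct the deformation attached to $z_1,z_2$, with $E_i$ and $S_i'$ so large that, for both $k$, the cochains $c,d,\beta$ factor through $E_i$ and are unramified outside $S_i'$.

Suppose that $c=c_k$ lifts along the tangent vector $(x_1,x_2)$. After scaling, there is a cochain $c^{(1)}$ satisfying the local conditions of $X_k$, with
$$\partial c^{(1)}=-\psi\cup c,\qquad\psi=x_1\psi_{z_1}+x_2\psi_{z_2}.$$
Then $c^{(1)}\cup d-\psi\cup\beta$ is a $2$-cocycle on $G_K$ modulo $p^{n_i}$, and its local invariants add up to zero. Above $S_i'$ the character $\psi$ vanishes and $c^{(1)}$ is orthogonal to $d$, so these places contribute nothing. Elsewhere the cocycle is unramified, except at the four new primes.

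The places of $K$ above the two primes of $\psi_z$ have Frobenius elements $\sigma$, $\sigma^{-1}$, $\sigma z$ and $\sigma^{-1}\tau z\tau$. Thus $c$ and $d$ vanish on their decomposition groups, and $\beta$ is an unramified cocycle there. By \eqref{eq:psi}, the invariants at these four places add up to $\pm x_lh_K(\beta(z)+\beta(\tau z\tau))$ for $z=z_l$, with a universal sign. The equation $\partial\beta=c\cup d$ gives
$$\beta([a,b])=\langle c(b),d(a)\rangle-\langle c(a),d(b)\rangle .$$
Since $\langle\tau v,\tau v'\rangle=-\langle v,v'\rangle$, we obtain $\beta(z_l)+\beta(\tau z_l\tau)=-o_k(a_l,b_l)$. In the limit, $\sum_lx_l\,o_k(a_l,b_l)=0$. If this holds for both $k$, then $x_1=x_2=0$.
\end{proof}

\begin{prop}\label{prop:nonzero}
We have $\kappa_m(\one)\neq0$.
\end{prop}
\begin{proof}
Let $\mathcal N$ be the set of $\chi\in\mathcal R$ such that $\kappa_m(\chi)=0$, $\dim\Sel_m(\chi)\leq1$, and all six groups $\Sel^j_\q(\chi)$ have even dimension. Suppose that $\kappa_m(\one)=0$. Then $\one\in\mathcal N$ by Proposition \ref{prop:parity} and Theorem \ref{thm:theta}(1).

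Let $\chi\in\mathcal N$ and let $\chi_t$ be any deformation. Near $t=0$, the module $Y_{\Sel_m}$ is generated by one element. Let $u\in\Lambda[1/p]$ be the value on this element of the class in Proposition \ref{prop:kolyvagin}(3). For small $t$, we have $\kappa_m(\chi_t)=0$ if and only if $u(t)=0$. Since $u(0)=0$, the function $u$ vanishes on a reduced irreducible curve $Z\subset\mathrm{Spec}\,\Lambda[1/p]$ through the origin. The points of $Z$ accumulate at the origin. By Lemmas \ref{lem:represent} and \ref{lem:parity} and Theorem \ref{thm:theta}(2), we have $\chi_t\in\mathcal N$ for all small $t\in Z$. In particular, $\mathcal N$ contains non-trivial characters.

Choose $\chi\in\mathcal N\setminus\{\one\}$ minimizing the sum of the dimensions of the six groups $\Sel^j_\q(\chi)$ and of all the strict groups. We claim that no classes satisfy the hypotheses of Proposition \ref{prop:obstruct} for this $\chi$. Otherwise, take the deformation given there and the corresponding curve $Z$. If the generic ranks of $Y_{X_1}$ and $Y_{X_2}$ on $Z$ were equal to their fibre dimensions at the origin, both modules would be free on $Z$ near the origin. Then $c_1$ and $c_2$ would lift along a non-zero tangent vector of $Z$. So one generic rank is smaller. At a general small point of $Z$, this dimension drops and no other dimension increases. This contradicts minimality and proves the claim.

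If a strict group $X$ contained a class $c\neq0$, then \eqref{eq:relax} would give $c_1',c_2'\in X^{\mathrm{rel}}$ with $c,c_1',c_2'$ linearly independent. The pairs $(c,c_1')$ and $(c,c_2')$ would contradict the claim. So all strict groups vanish. Starting from $\kappa_m(\chi)=0$ and removing one prime at a time with Proposition \ref{prop:kolyvagin}(1) and (2), we obtain $\kappa_1(\chi)=0$.

Now apply Theorem \ref{thm:theta}(3). Either $\Sel^0_\p(\chi)$ and $\Sel^0_{\bar\p}(\chi)$ are both non-zero, or $\Sel^1_\q(\chi)$ and $\Sel^2_\q(\chi)$ are both non-zero for some $\q$. In each case we have two groups with self-dual conditions and zero intersection. Both have dimension at least two, by parity. Two independent classes from each of them contradict the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The parity assertion is Proposition \ref{prop:parity}. The $i$-th class defining $\kappa_m(\one)$ restricts over $K[m_i]$ to the Kummer class of $p^{2e}P_{m_i}$. Both the kernel of this restriction and the $\lambda$-power torsion of $A(K[m_i])$ are killed by $p^e$. If, for every $C$, the point $P_{m_i}$ were divisible by $\lambda^C$ modulo torsion for most $i$, then $\kappa_m(\one)$ would vanish. So there is a $C$ for which $P_{m_i}$ is not so divisible for most $i$. For each $n$, the primes dividing $m_i$ have level $n$ for most $i$.
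\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:converse}]
The implication $\Leftarrow$ and the last assertion are in \cite{GZ,KL}. Assume that $r^+=r$. By Proposition \ref{prop:parity}, the sign of $f$ is $(-1)^r$. By \cite[Theorem B]{FH}, there is a $K$ in which all primes dividing $6Np$ split and for which $f\otimes\eta_K$ has analytic rank $1-r$. Then $r^-=1-r$, so $P_1$ has infinite order by Theorem \ref{thm:main}. By the Gross--Zagier formula, $L(f,s)L(f\otimes\eta_K,s)$ has a simple zero at $s=1$.
\end{proof}

\section{Proof of Theorem \ref{thm:theta}}\label{sec:theta}
Fix $j\in\{1,2\}$ and write $F,M,\eta$ for $F_j,M_j,\eta_j$. Until we pass to limits, $Q$ is a finite set of rational primes outside $S$ which split completely in $\tK$. Let $\Sigma_0$ and $\Sigma$ be the sets of places of $F$ above $S_j$ and above $S_j\cup Q$. ``Bounded'' means $p$-adically bounded, independently of $Q$. Let $\pi$ be the automorphic representation of $f$, and $\pi_F$ its base change to $F$.

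\subsection{Unitary groups and $p$-adic forms}
Let $B=M\oplus\mathbf jM$ be the quaternion algebra with $\mathbf j^2=-1$. It is ramified exactly at the two real places, so $\pi_F$ transfers to a representation $\pi^B$ of $B^\times/F^\times$ which is trivial at infinity. With the reduced norm, $B$ is a definite hermitian plane over $M$, and its unitary group is
$$\sH=\{(b,t)\in B^\times\times M^\times:\mathrm Nb=\mathrm Nt\}/F^\times .$$
Here $(b,t)$ acts by $x\mapsto bxt^{-1}$ and has determinant $\bar t/t$. The determinant identifies the stabilizer $\sT$ of $1\in B$ with the norm one torus $M^1$.

Let $W=Me_1\oplus W_0\oplus Me_4$ be the skew-hermitian space in which $e_1,e_4$ is a hyperbolic pair and $W_0$ is $B$ with its form multiplied by $\pm\sqrt{D_K}$. Put $\sG=\mathrm U(W)$. Choose the sign so that the Lie algebras of the associated abelian varieties have multiplicity $3$ at the two embeddings of $M$ extending $K\subset\CC$. We use the lattice $\cO_M\oplus\mathbf j\cO_M$ in $B$, and a self-dual lattice in $W$ which respects the decomposition and meets $Me_1$ in $\cO_Me_1$.

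For each place $v$ of $F$ split in $M$, choose $w\mid v$. Above a rational prime split in $K$, we take all these $w$ above the same prime of $K$, which is $\p$ if $v\mid p$. Lattice bases at $w$ adapted to the decompositions give $\sH(F_v)=\GL_2(F_v)$ and $\sG(F_v)=\GL_4(F_v)$. Let $\sP\subset\GL_4$ be the upper parabolic subgroup of type $(3,1)$, with unipotent elements $n(b)$. Write $\varpi$ for a uniformizer, equal to $p$ if $v\mid p$, and $q_v$ for the order of the residue field. We use the following levels.
\begin{itemize}
\item At $v\in\Sigma_0$: the matrices congruent to some $n(b)$ modulo $\varpi^s$, with $s$ large.
\item At $v\mid Q$: the elements of the upper parahoric subgroup of type $(2,2)$ whose upper left block has determinant $1$ modulo $\varpi$.
\item Elsewhere: the stabilizer of the lattice.
\end{itemize}

A form of weight $k$ is a section of $\underline\omega^k$ on the Shimura variety of the similitude group of $W$, where $\underline\omega$ is the determinant of the Hodge bundle. Forms on $\sG$ are extended by zero to the other components. An \emph{Igusa point} is a $\CC_p$-point of infinite level with good ordinary reduction, whose level structure at $p$ is integral and carries the standard submodule to the multiplicative part. The standard submodule is the span of the first three basis vectors at each $w\mid\p$, together with its annihilator at $\bar w$. The level structure trivializes $\underline\omega$, so forms become functions on Igusa points. Let $\|\cdot\|$ be the supremum norm.

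We use two standard facts; see \cite[Chapter 8]{Hid}, \cite[\S\S3--4]{Hsi} and \cite{Lan12,Lan13}.

(a) Translations by $\sG(\A_f^p)$ preserve the norm. For $v\in\Sigma_0$ and $a\in\cO_v^\times$, put
$$\mathrm U_v=\sum_{b\in(\cO_v/\varpi)^3}n(b)\,\mathrm{diag}(1,1,1,\varpi^{-1}),\qquad\langle a\rangle_v=\mathrm{diag}(1,1,1,a),$$
and multiply them by $p^{k-3}$ and $a^{-k}$, respectively, if $v\mid p$. All these operators come from operators of norm at most one on $p$-adic forms, which do not depend on $k$.

(b) The cusps of the Igusa tower are represented by the line $Me_1$ together with elements $g\in\sG(\A_f^p)\times\sP(\cO_{F,p})$. Let $a_0(\Psi,g)$ and $a_1(\Psi,g)$ be the Fourier--Jacobi coefficients of $\Psi$ of index $0$ and $1$ there, evaluated at the origin and divided by the CM period. Their absolute values are at most $\|\Psi\|$.

\begin{lem}\label{lem:lift}
Let $\Psi$ have weight one, $\|\Psi\|\leq1$, and $|a_0(\Psi,g)|\leq p^{-n}$ at all cusps of the Igusa tower. Then there is a cusp form $\Psi'$ of the same level and of some weight $k\geq3$ with $\|\Psi-\Psi'\|\leq p^{-n}$.
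\end{lem}
\begin{proof}
Let $\mathrm{Ig}$ be the Igusa cover, of the given level, of the ordinary locus of a smooth toroidal compactification. Its Stein factorization $\mathrm{Ig}^*$ over the minimal compactification is affine. The boundary of $\mathrm{Ig}$ is proper and flat with reduced fibres, and its connected components are contracted to disjoint sections of $\mathrm{Ig}^*$. So some section of $\underline\omega$ on $\mathrm{Ig}^*$ divisible by $p^n$ has the same constant terms as $\Psi$. Subtract it from $\Psi$.

Let $\mathcal X$ be the normalization of the integral minimal compactification in the Shimura variety of the given level. Then $\mathrm{Ig}^*$ is open and closed in the ordinary locus of $\mathcal X$. Extend the difference by zero, and multiply it by a large power of the Hasse invariant, with exponent divisible by $p^n$. This does not change its values modulo $p^n$. The product extends modulo $p^n$ to a section over $\mathcal X$ of $\underline\omega^k$ tensored with the ideal of the boundary. For large $k$ it lifts to characteristic zero, since $\underline\omega$ is ample on $\mathcal X$.
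\end{proof}

\subsection{The theta lift}
Consider the Weil representation of $\sH\times\sG$ attached to $\mathrm{Hom}_M(W,B)$, with trivial splitting characters. At a split place it acts on functions of $X=(X_1,X_2,X_3,X_4)\in\mathrm M_{2\times4}(F_v)$ by
\begin{equation}\label{eq:weil}
\omega(h,g)\Phi(X)=|\det h|^{-2}|\det g|\,\Phi(h^{-1}Xg).
\end{equation}
Write $X_{12}=(X_1,X_2)$. We use the Gaussian at infinity and the standard unramified vector outside $\Sigma$. The kernel $\theta(h,g;\Phi)$ then has weight one in $g$, and transforms by $\det^{-1}$ under $\sH$ at each real place.

Put $\mathcal C=M^1(F)\backslash M^1(\A_f)/\prod_{v\notin\Sigma}M^1(\cO_v)$. A smooth function $u$ on $M^1(F)\backslash M^1(\A)$, unramified outside $\Sigma$, has \emph{weight one} if $u(tz)=z_1z_2u(t)$ for $z=(z_1,z_2)\in M^1(F_\infty)$. Then $\hat u(t)=u(t)\prod_{v\mid p}t_w$ is a continuous $\CC_p$-valued function on $\mathcal C$, and such functions are dense. A ring class character $\chi$ of $K$ defines the function $t/\bar t\mapsto\chi(\mathrm N_{M/K}t)$ on $\mathcal C$.

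Let $\phi\in\pi^B$ be spherical outside $\Sigma_0$; it is chosen in Proposition \ref{prop:fj}. For $u$ of weight one, put
$$\Theta_Q(u)(g)=\int_{\sH(F)\backslash\sH(\A)}\theta(h,g;\Phi)\,\phi(h)\,u(\det h)\,dh,$$
where maximal compact subgroups have volume one and, for $v\in\Sigma$,
$$\Phi_v(X)=\mathrm{vol}(\mathcal K_v)^{-1}\,1_{\mathcal K_v}(X_{12})\,1_{\mathrm M_2(\cO_v)}(X_3,X_4).$$
Here $\mathcal K_v\subset\GL_2(\cO_v)$ is any open subgroup fixing $\phi$ and $u\circ\det$. The next proof shows that its choice is immaterial.

\begin{lem}\label{lem:bound}
We have $\|\Theta_Q(u)\|\leq C\sup|\hat u|$ with $C$ independent of $Q$ and $u$.
\end{lem}
\begin{proof}
Integrate first over the maximal compact subgroup. This writes $\Theta_Q(u)$ as a fixed finite rational combination of the functions $\theta(h,g;\Phi^h)$, with $h_p=1$. Here $\Phi^h_\Sigma(X)=\phi(hX_{12})u(\det hX_{12})$ if $X$ is integral and $X_{12}\in\GL_2(\cO_\Sigma)$, and $\Phi^h_\Sigma(X)=0$ otherwise.

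Each of these functions is the pull-back of a Siegel theta constant $\theta_\Phi=\sum_{x\in\Q^{16}}\Phi(x)e^{\pi i\,{}^txZx}$ under the map of Shimura varieties given by $\mathrm{Hom}_M(W,B)$. This map preserves Igusa points. The multiplicative Lagrangian consists of the homomorphisms which kill the standard submodule. Its Schr\"odinger model is obtained from \eqref{eq:weil} by Fourier transform in $X_4$, which leaves $\Phi^h$ unchanged. Away from $p$, Weil operators and changes of model have $p$-integral entries, as do their inverses.

It therefore suffices to bound $\theta_\Phi\theta_{\Phi'}$ at Igusa points by a constant times $\sup|\Phi|\sup|\Phi'|$, for $\Phi,\Phi'$ supported on $p$-integral vectors. This product is a Siegel form of weight one whose level at $p$ is of $\Gamma_1(p^s)$ type. (If $p=2$, first replace $\Phi(x)$ by $\Phi(x/2)$, at the cost of a fixed constant.) Its Fourier coefficients satisfy the bound. The claim follows from the $q$-expansion principle, as the Siegel Igusa tower is irreducible \cite[V.7]{FC}.
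\end{proof}

Thus $\hat u\mapsto\Theta_Q(u)$ extends to a bounded measure on $\mathcal C$ with values in $p$-adic forms. We write $\Theta_Q[\hat u]$ for its value on a continuous function $\hat u$.

\begin{lem}\label{lem:hecke}
Let $u$ be a character of weight one.
\begin{enumerate}
\item At split $v\notin\Sigma$, the form $\Theta_Q(u)$ has the Hecke eigenvalues of $(\pi_{F,v}\otimes u_w)\boxplus|\cdot|^{1/2}\boxplus|\cdot|^{-1/2}$.
\item At $v\in\Sigma_0$, the operators $\mathrm U_v$ and $\langle a\rangle_v$ act by $q_v^2$ and $1$ if $v\nmid p$, and by $1$ and $a^{-1}$ if $v\mid p$.
\item At $v\mid Q$, the parahoric subgroup acts by $u_w$ of the determinant of the upper left block.
\item For a further prime $r$, a sum of translates of $\Theta_{Q\cup\{r\}}(u)$ at $r$ is equal to
$$\prod_{v\mid r}r^4\bigl(1-a_rr^{-2}u_w(r)^{-1}+r^{-3}u_w(r)^{-2}\bigr)\cdot\Theta_Q(u).$$
\end{enumerate}
\end{lem}
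\begin{proof}
Part (1) is the unramified theta correspondence, and (3) follows from the formula for $\Phi^h$. In (2), the congruence $X_4+(X_1,X_2,X_3)b\equiv0$ has $q_v$ solutions modulo $\varpi$, and \eqref{eq:weil} contributes another factor $q_v$. In (4), sum the translates of $\Phi_v$ over $\GL_4(\cO_v)$ modulo the parahoric subgroup. The result is $r^4$ times the characteristic function of the integral $X$ of rank two modulo $r$. M\"obius inversion over the sublattices of $\cO_v^2$ expresses this through the unramified vector, and gives the stated factor.
\end{proof}

By linearity and continuity, these identities hold for the measure $\Theta_Q$, with character values replaced by translations. Hence they hold up to $O(p^{-n})$ for a function on $\mathcal C$ which is a character modulo $p^n$.

\subsection{Non-vanishing}
\begin{prop}\label{prop:fj}
For some $\phi$ we have $\Theta_\emptyset[\one]\neq0$.
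\end{prop}
\begin{proof}
\emph{Step 1: the coefficient of index one.} Suppose that $\phi$ is fixed by the integral upper unipotent matrices at $\Sigma_0$. The coefficient $a_1$ collects the terms of the theta series with $\mathrm N(X(e_1))=1$. These vectors form one orbit, with stabilizer $\sT$, and locally the integral ones form one orbit under the maximal compact subgroup. So we may put $X(e_1)=1$ and integrate over $\sT(F)\backslash\sT(\A)$. At $v\in\Sigma_0$ we then have
$$X_{12}=\begin{pmatrix}1&b\\0&d\end{pmatrix}=\begin{pmatrix}1&0\\0&d\end{pmatrix}\begin{pmatrix}1&b\\0&1\end{pmatrix}.$$
Hence the Schwartz function is a product for the decomposition $B=M\oplus\mathbf jM$. For $g\in\mathrm U(W_0)(\A_f^p)$ and $n$ in the Heisenberg group over $\A_f^p$, we obtain
\begin{equation}\label{eq:fj}
a_1(\Theta_\emptyset(u),ng)=J(ng)\,\xi_g(\phi|_{\sT}\cdot u).
\end{equation}
Here $J$ is a Jacobi theta function independent of $\phi$ and $u$. For each $g$ it is non-zero for some $n$. The factor $\xi_g(u)$ is the value at $g$ of the theta lift of $u$ from $\sT$ to $\mathrm U(W_0)$. For a character $u$, its Schwartz function at $v\in\Sigma_0$ is $u_w(d)1_{\cO_v^\times}(d)1_{\cO_v}(d')$.

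\emph{Step 2: the measures $\xi_g$.} The number $\xi_g(u)$ is a combination of theta constants at an ordinary CM point. As in Lemma \ref{lem:bound}, $\xi_g$ is a bounded measure on $\mathcal C$. Up to a scalar it has coefficients in a discretely valued field, by the $q$-expansion principle and because the Igusa tower is \'etale.

Let $u$ be a character of weight one. By the Rallis inner product formula, that is, the Siegel--Weil formula \cite{Ich} for the anisotropic space $W_0$, the square norm of the lift of $u$ is a non-zero multiple of $L^{\Sigma_0}(1,u(t/\bar t))$ times local integrals at $\Sigma_0$. The $L$-value is non-zero, because the Hecke character is unitary. The local integrals are positive, because the Schwartz functions are supported on units $d$. By weak approximation, $\xi_g(u)\neq0$ for some $g$.

Fix a level away from $p$. The characters of $\mathcal C$ of that level form finitely many two-dimensional polydiscs, each containing some $\hat u$. On each polydisc, some $\xi_g$ is therefore non-zero. Take norms to the Iwasawa algebra of a small open subgroup $\Z_p^2\subset\sT(\cO_{F,p})$. We find a non-zero power series in two variables which vanishes at the restriction of every common zero of the $\xi_g$ of that level.

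\emph{Step 3: toric periods.} By Lemma \ref{lem:image}(1), $\pi_F$ is not isomorphic to its twist by the character of $M/F$. So no non-zero vector of $\pi^B$ vanishes on $\sH(\A)$. By strong approximation and the choice of $S_j$, some pure tensor $\phi$, spherical outside $\Sigma_0$, has $\phi(1)\neq0$.

For such a $\phi$ and $v\mid p$, consider the functional $\delta:\phi_v'\mapsto(\phi_v'\otimes\phi^v)(1)$. It is invariant under a cocompact lattice in $\mathrm{PGL}_2(\Q_p)$. Suppose that it vanishes on all but finitely many eigenspaces of $\sT(\cO_v)$. Then its stabilizer has a non-zero Lie algebra normalized by the lattice, and so is open. Thus $\delta$ is a smooth vector with non-compact stabilizer, contrary to the decay of the matrix coefficients of $\pi_{F,v}$.

Apply this at the two places above $p$ in turn. We find infinitely many characters $\nu_1$, and for each of them infinitely many $\nu_2$, such that an eigenvector of $\sT(\cO_{F,p})$ with character $(\nu_1,\nu_2)$ is non-zero at $1$. The components of these vectors away from $p$ are fixed. Each pair $(\nu_1,\nu_2)$ therefore extends to a finite order character $\nu$ of $\mathcal C$, of fixed level away from $p$, for which the $\nu$-period on $\pi^B$ is non-zero. By Weierstrass preparation, the power series of Step 2 does not vanish at all these pairs. So we can fix $\nu$ with a non-zero period and with $\xi_g[\nu]\neq0$ for some $g$.

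\emph{Step 4: the choice of $\phi$.} At each $v\in\Sigma_0$, take the vector whose Kirillov function is supported on $\cO_v^\times$ and on which $\sT(\cO_v)$ acts by $\nu$. It satisfies the assumption of Step 1, and it is a test vector for the local $\nu$-equivariant functional. Hence $\phi|_\sT=\sum c_{\nu'}\nu'$ with $c_\nu\neq0$. The functions $g\mapsto\xi_g[\nu']$ have distinct central characters, so $\sum c_{\nu'}\xi_g[\nu']\neq0$ for some $g$. Now let $\hat u$ tend to $\one$ in \eqref{eq:fj}.
\end{proof}

Fix this $\phi$ for each $j$. Let $\mathcal R$ be the set of tame characters $\chi$ such that $\lim_i\|\Theta_{Q_i}[\chi_i^{\pm1}]\|>0$ for both signs and both $j$. Here $\chi_i^{\pm1}$ is lifted arbitrarily to an $\cO$-valued function. Proposition \ref{prop:fj} gives Theorem \ref{thm:theta}(1).

At a new prime of a deformation, each factor in Lemma \ref{lem:hecke}(4) tends to $\det(1-\sigma\mid V)\neq0$. So the limit stays positive when any of the new primes are added to $Q$. By Lemma \ref{lem:bound}, it stays positive when $\chi$ is then replaced by $\chi_t$ with $t$ small. This gives Theorem \ref{thm:theta}(2).

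\subsection{Constant terms}
\begin{prop}\label{prop:constant}
If $\chi$ is tame and $\kappa_1(\chi)=0$, then $a_0(\Theta_{Q_i}[\chi_i^{\pm1}],g)\to0$, uniformly over the cusps $g$ of the Igusa tower.
\end{prop}
\begin{proof}
Fix $Q=Q_i$. Let $\Gamma$ be the quotient of $\Gal(K[Q]/K)$ by the decomposition groups above $S$. In Steps 1--3, $u$ is a character of $K^\times\A_\Q^\times\backslash\A_K^\times$ of infinity type $z/\bar z$. We assume that it is ramified at $p$ and at every prime of $Q$, and that its $p$-adic avatar $\hat u$ factors through $\Gamma\times\Gal(K_\infty/K)$. It is then trivial at the non-split finite places. We also write $u$ for its pull-back to $M$. The sign $\doteq$ denotes equality up to a factor $c\,u(a)$, with a constant $c\neq0$ and an id\`ele $a$ independent of $u$ and $Q$.

\emph{Step 1: Waldspurger's formula.} Let $\Pi$ be $\pi$ or $\pi\otimes\eta$, with the torus $K^\times$, or $\pi_F$, with the torus $M^\times$. At split places, conjugate the torus to $\mathrm{diag}(t_w,t_{\bar w})$. Consider pure tensors $\varphi\in\Pi$ which are of lowest weight at infinity and spherical at the non-split finite places. By local multiplicity one,
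$$\int\varphi(t)u^{-1}(t)\,dt=\mathcal P(\Pi,u)\prod_{v\ \mathrm{split}}\frac{\int\mathcal W_v(y)u_w^{-1}(y)\,d^\times y}{L(\frac12,\Pi_v\otimes u_w^{-1})},$$
where the $\mathcal W_v$ are the Kirillov functions. Waldspurger's formula \cite{Wal} says that the product of $\mathcal P(\Pi,u)$ and the analogous constant for $u^{-1}$ is a fixed multiple of $L(\frac12,\Pi\times u)$. A rational element normalizing the torus exchanges the two periods. The local functional equations then give
$$\mathcal P(\Pi,u)^2\doteq L(\tfrac12,\Pi\times u)\prod_{v\ \mathrm{split}}\epsilon(\tfrac12,\Pi_v\otimes u_w^{-1}).$$
The $L$-function for $\pi_F$ is the product of the other two. The same holds for the $\epsilon$-factors above $pQ$, since these primes split completely in $M$. The remaining $\epsilon$-factors are $\doteq1$. Therefore
\begin{equation}\label{eq:factor}
\mathcal P(\pi_F,u)^2\doteq\mathcal P(\pi,u)^2\,\mathcal P(\pi\otimes\eta,u)^2 .
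\end{equation}

\emph{Step 2: the constant term is a toric period.} We claim that
\begin{equation}\label{eq:constant}
a_0(\Theta_Q(u),g)=\mathcal B_g[\hat u]\,\mathcal P(\pi_F,u)
\end{equation}
for a measure $\mathcal B_g$ which is bounded independently of $g$. We may take $g_p\in\sP(\cO_{F,p})$, $g_v\in\GL_4(\cO_v)$ for $v\mid Q$, and the rest of $g$ in a fixed finite set. We may also take $\mathcal K_v$ independent of $u$, and equal to $\GL_2(\cO_v)$ for $v\mid Q$, if we multiply $\Phi_v$ by $u_w(\det X_{12})$. The constant term is the theta lift to $\mathrm U(W_0)$ whose Schwartz function at a split place is
$$\Phi_v'(Y)=\int(\omega(g_v)\Phi_v)(0,Y,X_4)\,dX_4 .$$

Let $v\mid Q$. Then $\Phi'_v$ is a function of integral $Y$ modulo $\varpi$, and $\Phi_v'(hY)=u_w(\det h)\Phi_v'(Y)$ for $h\in\GL_2(\cO_v)$. As $u_w$ is ramified, $\Phi'_v$ is supported on $\GL_2(\cO_v)$. Let $v\mid p$. Then $\Phi_v'$ is zero, or is a fixed multiple of $u_w(\det Yg')1_{\mathcal K_v}(Yg')$ with $g'\in\GL_2(\cO_v)$. In both cases $\Phi'_v(Y)$ is the value at $\hat u$ of a bounded measure, times $u_w(\det Y)\Phi^0_v(Y)$. The function $\Phi_v^0$ is supported on $\GL_2(\cO_v)$. It is the characteristic function of that group if $v\mid Q$, and lies in a fixed finite set if $v\mid p$.

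Now $\mathrm{Hom}_M(W_0,B)=B\otimes_FM$ is the tensor product of the quadratic space $B$ and a symplectic plane, and $\sH$ acts through $\mathrm{GO}(B)\times\GL_2$. The two resulting splittings over $\sH$ differ by an automorphic character which is trivial at the split places, so they agree. Integration over the kernel $B^1$ of the determinant gives the Shimizu lift of $\phi$, which lies in $\pi_F$ \cite{Shz}. The remaining integral is its toric period against $u^{-1}$.

The Kirillov function of the Shimizu lift at $y$ is an integral of $\Phi'_v$ over $\det Y=y$. At $v\mid pQ$, the function $u_w(\det Y)\Phi_v^0(Y)$ thus gives $u_w(y)$ times a fixed function supported on $\cO_v^\times$. Its zeta integral is independent of $u$, and equals $1$ if $v\mid Q$. The local $L$-factors there are $1$ if the conductor of $u$ at $p$ is large, as we now assume. At the other places the data lie in a fixed finite set. They contribute fixed Laurent polynomials in finitely many $u_w(\varpi)$. This proves \eqref{eq:constant}.

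\emph{Step 3: the periods over $\Q$.} For $f'\in\{f,f\otimes\eta\}$, consider the following vector. It has Kirillov function $u_\p1_{\Z_p^\times}$ at $p$, it is the translate of the spherical vector by $\left(\begin{smallmatrix}1&1/r\\0&1\end{smallmatrix}\right)$ at $r\in Q$, and it is new elsewhere. As in \cite[\S5]{BDP}, its toric period is a sum over the Heegner points $x_t$ of conductor $Q$. After removing the CM period and the volume, it equals
$$\mathcal L_{f'}[\hat u]=\sum_{t\in\mathrm{Pic}(\Z+Q\cO_K)}\hat u(t)^{-1}\Bigl(\sum_{p\nmid n}a_n(f')\,n^{-1}\hat u_\p(b_tn)\,q^n\Bigr)(x_t).$$
Here the representatives $t$ are prime to $p$, and the $b_t$ are $p$-adic units independent of $u$. By the $q$-expansion principle, $\mathcal L_{f'}$ is an integral measure. The zeta integral at $r$ is a Gauss sum divided by $r-1$, and this denominator matches the volume. Hence $\mathcal L_{f'}[\hat u]\doteq\mathfrak g(u)\mathcal P(\pi_{f'},u)$, where $\mathfrak g(u)$ is a Gauss sum of conductor $Q$. The inverse $\pm\mathfrak g(u^{-1})/Q$ of this sum is the value of an integral measure. Together with \eqref{eq:factor} and \eqref{eq:constant}, this gives
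\begin{equation}\label{eq:square}
a_0(\Theta_Q[\hat u],g)^2=\mathcal B'_g[\hat u]\,\mathcal L_f[\hat u]^2
\end{equation}
with bounded measures $\mathcal B_g'$.

A bounded measure on $\Z_p$ which kills almost all finite order twists of one character is zero. So \eqref{eq:square} remains true when $\hat u$ is replaced by any character $\vartheta$ of $\Gamma$ ramified at every prime of $Q$.

\emph{Step 4: logarithms.} Let $\mathrm{Fr}$ be the quotient by the canonical subgroup, on the component of the ordinary locus of $X_0(N)$ containing $\infty$. Put $\epsilon_p=0$ if $p\mid N$ and $\epsilon_p=1$ otherwise. On this component,
$$\sum_{p\nmid n}a_nn^{-1}q^n=\log\alpha-\frac{a_p}p\log\alpha\circ\mathrm{Fr}+\frac{\epsilon_p}p\log\alpha\circ\mathrm{Fr}^2 ;$$
see \cite{BDP,LZZ}. We recall the short argument, which also appears in \cite{BT}. Both sides are analytic on residue discs and have the same differential, so their difference is constant on residue discs. Both are killed by the Atkin operator $U_p$. For the right side this holds because the corresponding map to $A$ has zero differential and takes torsion values at cusps. The $p$ points occurring in $U_p$ lie in one residue disc, so the difference is zero.

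On Heegner points, $\mathrm{Fr}$ acts through a prime above $p$. Therefore
$$\mathcal L_f[\vartheta]=\Bigl(1-\frac{a_p}p+\frac{\epsilon_p}p\Bigr)\sum_t\vartheta(t)^{-1}\log\alpha(x_t).$$
Let $\gamma_r\in\Gamma$ generate the inertia group at $r$. After multiplication by $\prod_{r\in Q}(\gamma_r-1)$, equation \eqref{eq:square} holds at every character of $\Gamma$. It is then an identity between elements of $\CC_p[\Gamma]$ with bounded coefficients. Clear denominators and apply $\chi_i^{\pm1}$ modulo $p^{n_i}$. The right side tends to zero by Proposition \ref{prop:kolyvagin}(4), while $\prod(\chi_i(\gamma_r)^{\pm1}-1)$ has a non-zero limit.
\end{proof}

\subsection{Galois representations}
Let $\Pi$ be a cuspidal representation generated by a form of weight $k\geq3$ and of our level. It is cohomological. By \cite[Theorem A.1]{Shin}, it has a base change to $\GL_4$ over $M$ which is an isobaric sum of conjugate self-dual discrete representations. The base change is compatible with $\Pi$ at the primes where $M$ and $\Pi$ are unramified, and at the primes split in $K$ or in $K_j$. By \cite{CH,Car12,Car14}, we obtain a semisimple representation $\rho_\Pi:G_M\to\GL_4(\overline\Q_p)$ with the following properties.
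\begin{itemize}
\item It satisfies $\rho_\Pi^\tau\simeq\rho_\Pi^\vee(1)$ and is unramified outside $\Sigma$ and $q_0$.
\item At $w$ above a prime split in $K$ or $K_j$, including $p$, its Frobenius-semisimple Weil--Deligne representation corresponds to $\Pi_w\otimes|\det|^{1/2}$.
\item At $w\mid\p$ it is de Rham, with the Hodge--Tate weights of $\varepsilon^{k+1}\oplus\varepsilon^k\oplus\varepsilon^{k-1}\oplus\varepsilon^{2-k}$.
\item It is a sum of terms $\rho'\otimes(1\oplus\varepsilon\oplus\dots\oplus\varepsilon^{b-1})$, and the terms with $b=1$ are pure of weight $-1$.
\end{itemize}

\begin{lem}\label{lem:local}
Suppose that $\Pi$ contains an eigenform on which the $\mathrm U_v$ act by $p$-adic units.
\begin{enumerate}
\item For $v\in\Sigma_0$, the restriction of $\rho_\Pi$ to the Weil group at $w$ has a one-dimensional quotient $\mu_w$. If $v\nmid p$, then $\mu_w(\varpi)=q_v\mathrm U_v^{-1}$ and $\mu_w(a)=\langle a\rangle_v$. If $v\mid p$, then $\mu_w(p)=\mathrm U_v^{-1}$ and $\mu_w(a)=a^2\langle a\rangle_v$. At $\bar w$ there is a stable line with character $\mu_{\bar w}=\varepsilon(\mu_w^\tau)^{-1}$.
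\item If $v\mid p$ and that line is stable under $G_M$, then its character $\mu$ satisfies $\mu\mu^\tau=\varepsilon$.
\item For $v\mid Q$, an inertia element $\gamma$ at $w$ satisfies $(\langle\gamma\rangle-1)(\gamma-1)(\gamma-\langle\gamma\rangle)=0$ in $\rho_\Pi$. Here $\langle\gamma\rangle$ is the corresponding diamond operator of the parahoric subgroup. The dual identity holds at $\bar w$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The part of finite slope for $\mathrm U_v$ embeds in the normalized Jacquet module for $\sP$, where $\mathrm{diag}(1,1,1,\varpi^{-1})$ acts as $q_v^{-3/2}$ times the unnormalized $\mathrm U_v$. Now $\Pi_w$ is a subquotient of the product of the generalized Steinberg representations given by its parameter. By the geometric lemma, the character of $\GL_1$ is the last term of one of their segments. It therefore gives a quotient of the Weil--Deligne representation. This remains true before Frobenius semisimplification, since the unipotent part of Frobenius commutes with the other operators. This settles the case $v\nmid p$. For $v\mid p$, the quotient has slope $k-2$, which is the extreme Hodge--Tate weight. So its kernel is weakly admissible, and the formula follows. The statement at $\bar w$ is obtained by duality.

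(2) The Hodge--Tate weight of $\mu$ at $\bar w$ is adjacent to no other weight. So $\mu$ lies in a term with $b=1$, and is pure of weight $-1$. Then $\varepsilon(\mu^\tau)^{-1}$ is a constituent of $\rho_\Pi$ with the same Hodge--Tate weight at $\bar w$. The weights are distinct, so it equals $\mu$.

(3) We may assume that the diamond character is non-trivial. The given vector survives in the Jacquet module of type $(2,2)$ \cite{MP}. Thus $\Pi_w$ is irreducibly induced from two spherical representations of $\GL_2$, the first twisted by a ramified character. So inertia acts semisimply, with eigenvalues $\langle\gamma\rangle$ and $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:theta}(3)]
Let $\chi\in\mathcal R$ with $\kappa_1(\chi)=0$, and put $U=V\otimes\chi$. We treat $\q=\bar\p$. The same proof applies to $\chi^{-1}$, and complex conjugation then gives the case $\q=\p$.

\emph{Step 1: congruences.} Approximate $\Theta_{Q_i}[\chi_i]$ by a classical form $\Theta_{Q_i}(u_i)$. Its norm is bounded above and below, and its constant terms tend to zero by Proposition \ref{prop:constant}. By Lemma \ref{lem:lift}, there are cusp forms whose distance from it tends to zero.

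Let $\mathbb T_i$ be the finite $\cO$-algebra acting on that space of cusp forms and generated by the operators of Lemma \ref{lem:hecke}(1)--(3), where in (1) we use the primes outside $S\cup Q_i$ that split completely in $M$. The eigenvalues in that lemma define homomorphisms $\mathrm{ev}_i:\mathbb T_i\to\cO/p^{n_i}$. Replace $\mathbb T_i$ by the corresponding local factor. Its nilradical comes from the action of $\GL_1$ on Jacquet modules at $\Sigma_0$. These have bounded length, so a bounded power of the nilradical is zero. After decreasing $n_i$, we may replace $\mathbb T_i$ by its reduced quotient.

Let $R_i$ be the image of $\mathbb T_i[G_M]$ in the product of the algebras $\mathrm{End}(\rho_\Pi)$, taken over the eigensystems of $\mathbb T_i$. By the Chebotarev theorem, the characteristic polynomials of elements of $G_M$ have coefficients in $\mathbb T_i$. The map $\mathrm{ev}_i$ sends them to those of $(T\otimes\chi_i)\oplus1\oplus\varepsilon$. By Lemma \ref{lem:hecke}, it sends $\mu_w$ to $\varepsilon$, $\mu_{\bar w}$ to $1$, and $\langle\gamma\rangle$ to $\chi_i(\gamma)$.

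In particular, $G_{\tK}$ has pro-$p$ image in each $\rho_\Pi$, so $G_M$ acts through $G_i$. Thus $R_i$ is generated as an algebra by a bounded number of group elements. It satisfies the polynomial identities of $4\times4$ matrices, and every group element is integral of degree four over $\mathbb T_i$. By Shirshov's height theorem \cite{DF}, $R_i$ is spanned over $\mathbb T_i$ by a bounded number of group elements.

Let $\mathbf T$ and $\mathbf R$ be the ultraproducts, and $\mathrm{ev}:\mathbf T\to\cO$ the limit map. Then $\mathbf R$ is a finitely generated $\mathbf T$-module, and $\overline R=\mathbf R\otimes_{\mathbf T}L$ has finite dimension. The image of $\mathbf R$ is a lattice in $\overline R$. Modulo $p^n$ it is a quotient of the ultraproduct of the rings $R_i\otimes_{\mathbb T_i}\cO/p^n$, which have bounded order. So $\Delta_M$ maps continuously to $\overline R^\times$, and its image spans $\overline R$. The algebra $\overline R$ is Cayley--Hamilton for the trace of $U\oplus1\oplus\varepsilon$. Hence
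$$\overline R/\mathrm{rad}\,\overline R=\mathrm{End}(U)\times L\times L,$$
and its simple modules are $U$, $1$ and $\varepsilon$.

\emph{Step 2: local idempotents.} Let $v\in\Sigma_0$. The Weil group at $\bar w$ has no invariants on $U\oplus\varepsilon$. So the left ideal of $\mathbf R$ generated by the elements $g-\mu_{\bar w}(g)$ contains an element $y$ which acts invertibly on $U\oplus\varepsilon$. It acts by zero on $1$. Let $y^\#\in\mathbf R$ be six times the adjugate of $y$, a polynomial in $y$ and the traces of its powers. Put $\delta=\tr y^\#$, so that $\mathrm{ev}(\delta)\neq0$.

In every $\rho_\Pi$, the element $y$ kills the line of Lemma \ref{lem:local}(1). Hence the image of $y^\#$ lies in this line. It follows that $\mathbf e=y^\#/\delta\in\mathbf R[1/\delta]$ is an idempotent lifting the projector onto $1$, and that
$$(g-\mu_{\bar w}(g))\mathbf e=0,\qquad\mathbf ex\mathbf e=\tr(\mathbf ex)\mathbf e\quad(x\in\mathbf R).$$
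Consequently, every $\overline R$-module which is an extension with quotient $1$ and submodule $U$ or $\varepsilon$ splits at $\bar w$. The same argument with right ideals and the quotient $\mu_w$ shows that such an extension with submodule $\varepsilon$ also splits at $w$.

\emph{Step 3: there is a non-split extension.} Take $\mathbf e$ for a place $v\mid p$, and suppose that $(1-\mathbf e)\overline R\mathbf e=0$. The module $(1-\mathbf e)\mathbf R[1/\delta]\mathbf e$ is finitely generated. By Nakayama's lemma, it is killed by some $a\in\mathbf T$ with $\mathrm{ev}(a)\neq0$. For most $i$, the image of $\mathbf e$ is then stable under $G_M$ in every $\rho_\Pi$ at which $a\delta\neq0$. Lemma \ref{lem:local}(2) gives
$$a\delta\bigl(\tr(y^\#g\,\tau g\tau)-\delta\,\varepsilon(g)\bigr)=0\qquad(g\in G_M).$$
Applying $\mathrm{ev}$ gives $\varepsilon(g)=1$ for all $g$, which is false.

So the projective cover $\overline R\mathbf e$ of $1$ has dimension greater than one. It contains $1$ only once, since $\mathbf e\overline R\mathbf e=L$. It therefore has a quotient $\mathcal E$ which is a non-split extension with quotient $1$ and submodule $U$ or $\varepsilon$.

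\emph{Step 4: the submodule is not $\varepsilon$.} Suppose that it is. By Step 2, $\mathcal E$ splits at all places above $\Sigma_0$. Inertia above $Q$ acts unipotently on $\mathcal E$, and $\chi$ is ramified there, so it acts trivially by Lemma \ref{lem:local}(3). Thus the class of $\mathcal E$ is unramified outside $q_0$ and trivial above $p$. By Kummer theory modulo $p^{n_i}$ and the finiteness of the class group, it comes from $\cO_M[1/q_0]^\times\otimes L$.

There is only one prime of $M$ above $q_0$. So this space is spanned by $q_0$ and a fundamental unit $\epsilon_F$ of $F$. Their logarithms at the two places of $F$ above $p$ are $(\log_pq_0,\log_pq_0)$ and $(\log_p\epsilon_F,-\log_p\epsilon_F)$, which are linearly independent. The class is therefore zero, a contradiction.

Hence $\mathcal E$ defines a non-zero class in $\rH^1(\Delta_M,U)$. By Step 2, it is trivial at both places above $\bar\p$. By Shapiro's lemma, it is a non-zero element of $\Sel^0_{\bar\p}(\chi)\oplus\Sel^j_{\bar\p}(\chi)$.
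\end{proof}

\end{document}
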